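\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newenvironment{enumeratei}{\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em,itemsep=.5ex]}{\end{enumerate}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\eset}{\varnothing}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\tod}{\Longrightarrow}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\LE}{LE}

\begin{document}
\title[Fluctuations of loop-erased random walk]{Gaussian and stable fluctuations for the length of loop-erased random walk in dimensions four and higher}
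\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_n$ be the length of the loop-erasure of an $n$-step simple random walk on $\dZ^d$. We find the limit law of its fluctuations for every $d\ge4$. The limit is Gaussian on the scale $\sqrt n$ for $d\ge7$, and on the scale $\sqrt{n\log n}$ for $d=6$. It is totally left-skewed and stable in lower dimensions, with index $3/2$ and scale $n^{2/3}$ for $d=5$, and with index $1$ and scale $n(\log n)^{-4/3}$ for $d=4$. In these two cases the whole length process converges in the $M_1$ topology. We also obtain the asymptotics of the variance and of the lower tail. In four dimensions the constants are explicit; for example, $\var L_n\sim(\E L_n)^2/(6\log n)$. The proof adapts the hub and single-big-jump method that Chatterjee and Dey developed for long-range first-passage percolation. Cut times serve as hubs, and long loops replace fast long edges.
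\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Model}
Let $(S_t)_{t\in\dZ}$ be a two-sided simple random walk on $\dZ^d$, $d\ge4$, with $S_0=0$. We write $S[a,b]$ both for the path between times $a$ and $b$ and for its set of vertices. Erasing the loops of this path in the order in which they are formed leaves a self-avoiding path $\LE[a,b]$, whose number of edges is $L[a,b]$. Put $L_n:=L[0,n]$.

Lawler showed that the length obeys a law of large numbers in these dimensions~\cite{Law80,Law91,Law95}. Our subject is the size and the law of the error in that theorem.

For a finite set $A$, let $e_A(y)$ be the probability that a walk from $y$ avoids $A$ at all positive times. The capacity of $A$ is $\cp(A):=\sum_{y\in A}e_A(y)$. Define
\[
 \mu_n:=\frac{\E L_n}{n},\qquad \kappa_n:=\frac{\E\cp(\LE[0,n])}{n},\qquad \bar p:=\Big(\frac d{2\pi}\Big)^{d/2}.
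\]
For $d\ge5$, the sequences $\mu_n$ and $\kappa_n$ have positive limits $\mu$ and $\kappa$, and we set $\lambda:=\bar p\kappa$. For $d=4$, $\mu_n\sim c(\log n)^{-1/3}$. These facts are recorded in Lemma~\ref{lem:const}.

\subsection{Main results}
We begin above dimension five.

\begin{thm}[Gaussian fluctuations]\label{thm:gauss}
\leavevmode
\begin{enumeratei}
\item If $d\ge7$, there is $\sigma^2\in(0,\infty)$ such that $\var L_n\sim\sigma^2n$ and $(L_n-\mu n)/\sqrt n\tod \mathrm N(0,\sigma^2)$.
\item If $d=6$, then $\var L_n\sim\mu^2\lambda\, n\log n$ and
\[
 \frac{L_n-\mu n}{\sqrt{n\log n}}\tod \mathrm N\Big(0,\frac{\mu^2\lambda}2\Big).
\]
\end{enumeratei}
\end{thm}

The factor $1/2$ is intended. Half of the variance for $d=6$ comes from loops that a typical walk does not have.

For the two remaining dimensions, extend $L_t$ to real $t\ge0$ by linear interpolation, and define
\begin{align*}
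 d=5:&\quad b_n:=\lceil(\lambda n)^{2/3}\rceil,&c_n&:=\mu,&
 \psi(\xi)&:=\int_0^\infty(e^{-i\xi u}-1+i\xi u)\,\frac{du}{u^{5/2}},\\
 d=4:&\quad b_n:=\Big\lceil\frac n{3\log n}\Big\rceil,&c_n&:=\mu_{b_n},&
 \psi(\xi)&:=\int_0^\infty(e^{-i\xi u}-1+i\xi u\mathbf 1_{u\le1})\,\frac{du}{u^{2}}-i\xi.
\end{align*}
Let $\cX$ be the L\'evy process with $\E e^{i\xi\cX(t)}=e^{t\psi(\xi)}$. It has no positive jumps and is stable with index $d/2-1$.

\begin{thm}[Stable fluctuations]\label{thm:stable}
If $d\in\{4,5\}$, then
\[
 \cX_n(t):=\frac{L_{nt}-c_nnt}{c_nb_n}\tod\cX(t)
\]
in $D[0,1]$ with the Skorokhod $M_1$ topology. Moreover,
\[
 \var L_n\sim\frac43\mu^2\lambda\,n^{3/2}\quad(d=5),\qquad
 \var L_n\sim\frac{(\E L_n)^2}{6\log n}\quad(d=4).
\]
\end{thm}

Both theorems rest on an exact tail estimate, which holds in all dimensions $d\ge4$. Let
\[
 \eps_n:=\begin{cases}\lambda n^{2-d/2},&d\ge5,\\ 1/(3\log n),&d=4,\end{cases}
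 \qquad \Psi(x):=\int_x^1(1-u)u^{-d/2}\,du.
\]

\begin{thm}[One long loop]\label{thm:tail}
For $d\ge4$, $x\in(0,1)$ and every $k\ge1$,
\[
 \pr\big(L_n\le(1-x)\E L_n\big)\sim\eps_n\Psi(x),\qquad
 \pr\big(L_n\ge(1+x)\E L_n\big)=o(\eps_n^k).
\]
For $d=4$ we also have $\kappa_n\sim\pi^2/(12\log n)$.
\end{thm}

The whole trace $S[0,n]$ has expected capacity asymptotic to $\pi^2n/(8\log n)$ when $d=4$~\cite{ASS19}. Thus loop-erasure keeps a vanishing fraction of the points but two thirds of the expected capacity.

The infinite path $\LE[0,\infty)$ has the law of the ray from the origin in the wired uniform spanning forest~\cite{BLPS01}. The number of its edges that are in place for good by time $n$ is
\[
 \rho_n:=\#\{0\le j<n:\LE[0,j]\cap S[j+1,\infty)=\eset\}.
\]

\begin{cor}[The infinite loop-erased walk]\label{cor:rho}
The limit laws for $L_n$ in Theorem~\ref{thm:gauss}, and in Theorem~\ref{thm:stable} at $t=1$, also hold for $\rho_n$.
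\end{cor}

\subsection{Heuristics: long loops and the two thresholds}
This subsection is not used in the proofs. A return at time $t$ to the site visited at time $s$ shortens the loop-erasure only if that site has not yet been erased. The chance of hitting a set from far away is proportional to its capacity. Effective returns should therefore occur at rate $\lambda(t-s)^{-d/2}\,ds\,dt$, and each should remove about $\mu(t-s)$ edges.

The measure $u^{-d/2}du$ has a finite first moment at infinity exactly when $d>4$, and a finite second moment exactly when $d>6$. These are the thresholds for linear growth and for diffusive fluctuations. For $d=4$ the prefactor $\lambda$ decays slowly with the scale, and it must be $1/(3\log n)$ to be consistent with $\mu_n\asymp(\log n)^{-1/3}$.

\subsection{Main idea and contribution}
Chatterjee and Dey~\cite{CD26} study a long-range first-passage metric on $\dZ$. They cut it at hubs, where it is additive, and show that a large negative deviation of a block comes from one fast long edge. The exact tail of that event gives a stable limit, and approximate monotonicity inside blocks gives $M_1$ convergence. We take this plan from them and carry it out on the time axis of the walk, in three parts.
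\begin{enumeratei}
\item \emph{Hubs.} The length is additive at cut times. Unlike the hubs of~\cite{CD26}, these are not regeneration times. We therefore use deterministic blocks and let nearby cut times control the error at each junction.
\item \emph{Linear control.} The length is not subadditive, but its maximum over subintervals is. This gives a linear upper bound for all subintervals at once, and a matching lower bound away from long loops.
\item \emph{One long loop.} Loops are dependent. In place of the independent long edges of~\cite{CD26}, we use a last-exit bound that is uniform in the conditioning. The same decomposition computes the probability that a long loop is effective.
\end{enumeratei}
Dimensions $4$ and $6$ correspond to the stable indices $1$ and $2$, which lie outside the range treated in~\cite{CD26}. For them we also need the law of the error at a single junction.

\subsection{Literature review}
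Loop-erased random walk was introduced in~\cite{Law80}. The logarithmic exponent $1/3$ for $d=4$ is due to Lawler~\cite{Law95}, and the precise escape probability to Lawler, Sun and Wu~\cite{LSW19}. Hutchcroft and Sousi~\cite{HS23} use concentration of the length in their study of the four-dimensional uniform spanning tree. Their bound on the probability of a fixed relative deviation has order $(\log\log n)/(\log n)^{2/3}$. They also find the order of the capacity of the loop-erased walk, for which Markering~\cite{Mar24} proves a law of large numbers.

The closest fluctuation results concern the trace of the walk. Adhikari and Okada~\cite{AO26} found a change of behavior at $d=6$ for the graph distance and the number of cut points. Adhikari, Okada and Shiraishi~\cite{AOS26} obtained stable limits for the graph distance and the effective resistance in dimensions $4$ and $5$, through a coupling with long-range percolation. They ask what happens for other functionals of the walk, and for distances in the uniform spanning tree. We know of no earlier limit law for the fluctuations of $L_n$ when $d\ge4$. We do not treat $d\le3$, or the tree distance between two prescribed vertices.

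Three further devices are borrowed. Estimates on gaps between cut times, with extra logarithms, appear in~\cite[Section~7.7]{Law91} and~\cite{BSZ03}. The dyadic decomposition~\eqref{eq:merge} goes back to Le Gall~\cite{LG86}. The use of backtracks to prove $\sigma^2>0$ follows Asselah, Schapira and Sousi~\cite{ASS18}.

\subsection{Notation}
All time intervals are intervals of integers. Constants $c,C$ may change between lines and may depend on $d$ and on parameters that have been fixed. We write $\sd$ for standard deviation, and set
\[
 h_n:=\begin{cases}1/\log(n+2),&d=4,\\1,&d\ge5,\end{cases}\qquad
 \Lambda(x):=\begin{cases}\log(x+2),&d=4,\\1,&d\ge5,\end{cases}\qquad q_n:=h_nn^{2-d/2}.
\]
A \emph{loop} is a pair of times $s<t$ with $S_s=S_t$. It starts at $s$, ends at $t$, has length $t-s$, and \emph{covers} each time $c$ with $s\le c<t$.

\subsection{Organization}
Section~\ref{sec:hubs} treats hubs, and Section~\ref{sec:linear} proves linear control. Theorem~\ref{thm:tail} is proved in Section~\ref{sec:tail}, Theorem~\ref{thm:gauss} in Section~\ref{sec:gauss}, and Theorem~\ref{thm:stable} with Corollary~\ref{cor:rho} in Section~\ref{sec:stable}.

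\section{Hubs and long loops}\label{sec:hubs}

\subsection{Known estimates}
Let $p_t(x):=\pr(S_t=x)$. We use the bound $p_t(x)\le Ct^{-d/2}$ and the local limit theorem $p_t(x)+p_{t+1}(x)\sim2\bar p\,t^{-d/2}$ for $|x|=o(\sqrt t)$. Capacity is monotone and subadditive, and $\cp(A)\le|A|$; see~\cite{LL10}. We need four further results.
\begin{enumerate}[label=(K\arabic*),leftmargin=3em]
\item The probability $\pi_n:=\pr(S[-n,0]\cap S[1,n]=\eset)$ is bounded away from zero if $d\ge5$, and equals $(\log n)^{-1/2+o(1)}$ if $d=4$~\cite[Chapters~3 and~4]{Law91}.
\item $\E\cp(S[0,n])\le Cnh_n$ for $n\ge1$. For $d=4$ see~\cite{ASS19}; otherwise this is trivial.
\item The path $\LE[0,j]$, read backwards and translated to start at $0$, has the law of $\LE[0,j]$~\cite[Lemma~7.2.1]{Law91}.
\item If $d=4$, then $\pr(S[-n,-1]\cap\LE[0,\infty)=\eset)\sim c(\log n)^{-1/3}$ for some $c>0$. This follows by taking expectations in~\cite[Theorem~1.1]{LSW19}.
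\end{enumerate}

For a walk from $x$, the last visit to a finite set $A$ takes place at time $t$ and site $y\in A$ with probability $p_t(y-x)e_A(y)$. Hence, for every $x$ and $g\ge1$,
\begin{equation}\label{eq:exit}
 \pr_x\big(S[g,\infty)\cap A\ne\eset\big)\le C\cp(A)\,g^{1-d/2}.
\end{equation}
Split $[0,n]$ into $\lceil\log^4n\rceil$ nearly equal pieces. Subadditivity, (K2) and Hoeffding's inequality give a constant $C_1$ such that
\begin{equation}\label{eq:cap}
 \pr\big(\cp(S[0,n])>C_1nh_n\big)\le Ce^{-c\log^2n},\qquad \E\big[\cp(S[0,n])^2\big]\le C(nh_n)^2.
\end{equation}

\begin{lem}[Long loops]\label{lem:loops}
\leavevmode
\begin{enumeratei}
\item For $r,\ell\ge1$, the probability that a loop of length at least $\ell$ starts in a given interval of length $r$ is at most $Crh_{r\wedge\ell}\,\ell^{1-d/2}$. The same holds with ``ends'' for ``starts''.
\item Let $1\le\ell\le n$, and let $I\subset[0,n]$ be an interval of length at most $20\ell$. The probability that a loop of length at least $\ell$ starts in $[0,n]$ and covers a point of $I$ is at most $Cq_\ell\Lambda(n/\ell)$.
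\end{enumeratei}
\end{lem}

\begin{proof}
(i) We may assume $\ell\ge2$. Cover the interval by pieces of length $\lceil(r\wedge\ell)/2\rceil$. A loop of length at least $\ell$ that starts in a piece ends at least $\ell/3$ steps after that piece. Apply~\eqref{eq:exit} to the trace of each piece, and then (K2). Time reversal gives the second statement.

(ii) By (i), loops starting within distance $\ell$ of $I$ contribute at most $Cq_\ell$. A loop that starts between $2^j\ell$ and $2^{j+1}\ell$ steps before $I$ and reaches $I$ has length at least $2^j\ell$. Such loops contribute at most $Cq_\ell2^{j(2-d/2)}$. Sum over $j\ge0$ with $2^j\ell\le n$.
\end{proof}

\subsection{Definition and the pivotal property}
A time $c\in[a,b]$ is a \emph{hub} of $[a,b]$ if it is an endpoint or if no loop contained in $[a,b]$ covers it. We allow $b=\infty$ in this definition. A hub of an interval is a hub of every subinterval containing it. An interval between consecutive hubs is a \emph{gap}. The \emph{defect} of $[a,b]$ at $z\in[a,b]$ is
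\[
 L[a,z]+L[z,b]-L[a,b].
\]

\begin{lem}[Pivotal property]\label{lem:pivot}
Let $a\le c\le b$.
\begin{enumeratei}
\item Let $y$ be the first vertex along $\LE[a,c]$ that belongs to $S[c,b]$, and let $u$ be the last visit to $y$ in $[c,b]$. Then $\LE[a,b]$ is the part of $\LE[a,c]$ up to $y$, followed by $\LE[u,b]$.
\item If $c$ is a hub of $[a,b]$, then $\LE[a,b]$ is $\LE[a,c]$ followed by $\LE[c,b]$.
\item If $c\le z\le c'$ and $c,c'$ are hubs of $[a,b]$, then $[a,b]$ and $[c,c']$ have the same defect at $z$. Its absolute value is at most $c'-c$.
\end{enumeratei}
\end{lem}

\begin{proof}
The vertices preceding $y$ are never revisited. So the loop-erasure at time $u$ is the part of $\LE[a,c]$ up to $y$, and the walk avoids this part afterwards. This proves (i). Part (ii) is trivial at an endpoint, and otherwise it is the case $u=c$ of (i). Part (iii) follows from (ii), because a length lies between $0$ and the elapsed time.
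\end{proof}

\subsection{Gaps between hubs}
Let $\Gamma$ be the largest length of a gap of $[0,n]$. For a fixed $z\in[0,n]$, let $W$ be the distance between the last hub of $[0,n]$ at or before $z$ and the first one at or after $z$. All bounds on $W$ are uniform in $z$.

\begin{lem}[Gaps]\label{lem:gaps}
Let $1\le g\le n$. A given interval $I\subset[0,n]$ of length $g$ contains no hub of $[0,\infty)$ with probability at most $Cq_g\Lambda(n/g)$. Moreover,
\[
 \pr(W\ge g)\le Cq_g\Lambda(n/g),\qquad \pr(\Gamma\ge g)\le C(n/g)q_g.
\]
\end{lem}

\begin{proof}
Call a time \emph{$r$-free} if no loop of length at most $r$ covers it. We first show that, for large $r$, an interval of length $r$ contains an $r$-free time with probability at least $1-q_r^{1/3}$.

Put $k=\lfloor\log^2r\rfloor$ if $d\ge5$ and $k=\lfloor(\log r)^{3/5}\rfloor$ if $d=4$. Let $v=\lfloor r/2k\rfloor$, and choose $k$ times $c_j$ in the interval at spacing $2v$. The events $\{S[c_j-v,c_j]\cap S[c_j+1,c_j+v]=\eset\}$ are independent and have probability $\pi_v$. The $j$th one makes $c_j$ a $v$-free time. By Lemma~\ref{lem:loops}(ii), the probability that no $c_j$ is $r$-free is at most
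\[
 e^{-k\pi_v}+Ckq_v\Lambda(r/v).
\]
By (K1), this is at most $q_r^{1/3}$ for large $r$.

We may assume that $g$ is large. Take $r=\lfloor g/9\rfloor$. Then $I$ contains three intervals of length $r$ whose $r$-neighborhoods use disjoint increments. So $I$ contains an $r$-free time with probability at least $1-q_r$. That time is a hub of $[0,\infty)$ unless a longer loop covers it, and Lemma~\ref{lem:loops}(ii) gives the first claim.

If $W\ge g$, then one of two fixed intervals of length $\lfloor g/3\rfloor$ next to $z$ lies inside a gap. This gives the bound for $W$. For $\Gamma$, use a grid of $O(n/g)$ intervals of length $\lfloor g/3\rfloor$, and exclude all longer loops starting in $[0,n]$ by Lemma~\ref{lem:loops}(i).
\end{proof}

Summing these tails gives, for $n\ge3$,
\begin{equation}\label{eq:W}
 \E W\le C\begin{cases}n/\log n,&d=4,\\ \sqrt n,&d=5,\\ \log n,&d\ge6,\end{cases}\qquad
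 \E W^2\le C\begin{cases}n^2q_n,&d\le6,\\ \sqrt n,&d\ge7,\end{cases}\qquad
 \E\Gamma\le C\begin{cases}\frac{n\log\log n}{\log n},&d=4,\\ n^{2/3},&d\ge5.\end{cases}
\end{equation}

Split $[0,n]$ into blocks of length $b$, the last possibly shorter, and let $X_i$ be their loop-erased lengths. Merge neighboring intervals in pairs until only one remains. Then
\begin{equation}\label{eq:merge}
 L_n=\sum_iX_i-\sum_{j\ge1:\ 2^jb<2n}\Sigma_j.
\end{equation}
Here $\Sigma_j$ is a sum of at most $Cn/(2^jb)$ independent defects, of intervals with lengths in $(2^{j-1}b,2^jb]$. Each defect is bounded by the corresponding $W$. Taking $b=1$ and using the triangle inequality in $L^2$, we get
\begin{equation}\label{eq:sd}
 \sd(L_n)\le C\begin{cases}n/\sqrt{\log n},&d=4,\\ n^{3/4},&d=5,\\ \sqrt n\log n,&d\ge6.\end{cases}
\end{equation}
Taking expectations instead gives, for $2\le b\le n$,
\begin{equation}\label{eq:mean}
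 |\mu_n-\mu_b|\le\frac bn+C\begin{cases}\log(2n/b)/\log b,&d=4,\\ b^{-1/2},&d=5,\\ (\log b)/b,&d\ge6.\end{cases}
\end{equation}

\subsection{Growth constants}
\begin{lem}\label{lem:const}
\leavevmode
\begin{enumeratei}
\item As $m\to\infty$, $\kappa_{km}\le\kappa_m+o(h_m)$ uniformly in $k\ge1$.
\item If $d\ge5$, then $\mu_n\to\mu>0$ and $\kappa_n\to\kappa>0$. Also $|\E L_n-\mu n|$ is $O(\sqrt n)$ for $d=5$ and $O(\log n)$ for $d\ge6$.
\item If $d=4$, then $\mu_n\sim c(\log n)^{-1/3}$ for some $c>0$.
\end{enumeratei}
\end{lem}

\begin{proof}
(i) Let $M$ be the largest capacity of the trace of a gap of $[0,m]$. Fix $\beta\in(0,1)$. If all gaps are shorter than $\beta m$, each lies in one of $O(1/\beta)$ fixed intervals of length $\lceil2\beta m\rceil$. By~\eqref{eq:cap} and Lemma~\ref{lem:gaps}, $\E M\le C\beta mh_m+o(mh_m)$, with $C$ independent of $\beta$. Hence $\E M=o(mh_m)$.

For $u\in[0,m]$, the path $\LE[u,m]$ lies in the union of $\LE[0,m]$ and the trace of one gap. Apply Lemma~\ref{lem:pivot}(i) to successive blocks of length $m$. This yields
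\begin{equation}\label{eq:subcap}
 n\kappa_n\le\lfloor n/m\rfloor(m\kappa_m+\E M)+m\mathbf 1_{\{m\nmid n\}},
\end{equation}
and (i) follows.

(ii) The convergence of $\mu_n$ and its rate follow from~\eqref{eq:mean}. The convergence of $\kappa_n$ follows from~\eqref{eq:subcap}. Counting the last visits to the vertices of $\LE[0,n]$ gives
\begin{equation}\label{eq:survive}
 L_n=\#\{0\le j<n:\LE[0,j]\cap S[j+1,n]=\eset\}.
\end{equation}
Thus $\mu_n\ge\pi_n\ge c$. With $G$ the Green function, $\cp(A)\ge|A|^2/\sum_{x,y\in A}G(x-y)$. Since $\E G(S_t)\le Ct^{1-d/2}$ is summable, the expected denominator for $A=\LE[0,n]$ is at most $Cn$. The Cauchy--Schwarz inequality gives $\kappa_n\ge c\mu_n^2$.

(iii) By (K3), the $j$th event in~\eqref{eq:survive} has the probability of $\{\LE[0,j]\cap S[-(n-j),-1]=\eset\}$. Suppose that $j$ and $n-j$ are both at least $n/\log n$. This event agrees with the event in (K4) under two conditions: $[j/2,j]$ contains a hub of $[0,\infty)$, and no loop of length at least $n/(2\log n)$ starts in $[-n,-1]$ and covers $-1$. By Lemmas~\ref{lem:loops} and~\ref{lem:gaps}, the conditions fail with probability $O(\log\log n/\log n)$. The other values of $j$ contribute $O(1/\log n)$ to $\mu_n$. Now apply (K4).
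\end{proof}

\section{Linear control}\label{sec:linear}

We fix a resolution $n/K_n$ and a tolerance $\theta=\theta_n$ by
\[
 K_n:=(\log n)^{2/5},\quad\theta:=n(\log n)^{-3/8}\quad(d=4);\qquad
 K_n:=(\log n)^{12},\quad\theta:=n(\log n)^{-9}\quad(d\ge5).
\]
Let $m$ be any integer in $[n/(8K_n),8n/K_n]$; we call such an $m$ \emph{admissible}. Put $K:=\lfloor n/m\rfloor$. Note that $m=o(\theta)$ and $\theta=o(\mu_nn)$. From now on, a \emph{long loop} is a loop contained in $[0,n]$ of length greater than $m$.

For $0\le i<K$, define the cell $I_i:=[im,(i+1)m]$ and the window $J_i:=[(i-1)m,(i+2)m]$. Let $X_i:=L[im,(i+1)m]$, and let $\Gamma_i$ be the largest gap length of $J_i$. A hub of $J_i$ that lies in $I_i$ is $m$-free, since a loop of length at most $m$ covering it would lie in $J_i$. Define
\[
 Y:=\sum_{i<K}\big(|X_i-\mu_nm|+\Gamma_i\big),\qquad \cG:=\{Y\le\theta\}.
\]

\begin{lem}[Linear control]\label{lem:linear}
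For every $k$, $\pr(\cG^c)=o(q_n^k)$. For large $n$, the following hold on $\cG$ for all $[a,b]\subset[0,n]$.
\begin{enumeratei}
\item $L[a,b]\le\mu_n(b-a)+C\theta$.
\item If all long loops contained in $[a,b]$ lie in one interval of length $\ell\ge0$, then $L[a,b]\ge\mu_n(b-a-\ell)-C\theta$.
\item If $b-a\ge3\theta-2$, then $[a,b]$ contains an $m$-free time.
\end{enumeratei}
\end{lem}

\begin{proof}
By~\eqref{eq:W}, \eqref{eq:sd} and~\eqref{eq:mean}, $\E Y=o(\theta)$. The summands of $Y$ lie in $[0,4m]$ and are independent within each residue class modulo $3$. Using $e^x\le1+2x$ on $[0,1]$ for each class gives
\[
 \pr(\cG^c)\le3\exp\Big(-\frac\theta{12m}+\frac{\E Y}{2m}\Big)\le3e^{-\theta/(24m)}.
\]
The ratio $\theta/m$ has order $(\log n)^{1/40}$ for $d=4$ and $(\log n)^3$ for $d\ge5$. This proves the first claim.

(i) For $u\in I_i$, splitting at the next hub of $I_i$ gives $L[u,(i+1)m]\le\Gamma_i+X_i$. By Lemma~\ref{lem:pivot}(i), applied cell by cell,
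\[
 L[a,b]\le2m+\sum_{I_i\subset[a,b]}(X_i+\Gamma_i)\le\mu_n(b-a)+2m+Y.
\]

(ii) Consider a cell $I_i\subset[a,b]$ that is disjoint from the given interval. If $\Gamma_i<m/2$, let $c_i$ and $c_i'$ be the first and last hubs of $J_i$ in $I_i$. They are hubs of $[a,b]$, and $L[c_i,c_i']\ge X_i-2\Gamma_i$. If $\Gamma_i\ge m/2$, then $X_i-2\Gamma_i\le0$. So $L[a,b]$ is at least the sum of $X_i-2\Gamma_i$ over these cells. There are at least $(b-a-\ell)/m-C$ of them.

(iii) The interval contains more than $2\theta/m$ cells. One of them has $\Gamma_i<m/2$, and so contains a hub of $J_i$.
\end{proof}

For $d=4$, the bound of a defect by $W$ loses a factor $\mu_n$. Linear control recovers it.

\begin{lem}[Defects]\label{lem:defect}
Let $\Delta$ be the defect of $[0,n]$ at $z$, and put $\bar\Delta:=\Delta/(\mu_nn)$. Suppose that $d\in\{4,5\}$ and $\nu\in\{1,2\}$, or that $d=6$ and $\nu=2$. Then, uniformly in $z$ and for each $x\in(0,1]$,
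\[
 \E|\bar\Delta|^\nu\le Cq_n,\qquad \E(|\bar\Delta|\wedge x)^\nu\le C\sqrt x\,q_n+o(q_n),
\]
with $C$ independent of $x$.
\end{lem}

\begin{proof}
For $d\ge5$, Lemma~\ref{lem:gaps} gives $\E(W\wedge xn)^\nu\le C(xn)^{\nu+2-d/2}$, which suffices. For $d=4$ it gives
\[
 \E(W\wedge y)^\nu\le Cy^\nu\frac{\log(2+n/y)}{\log n},\qquad n^{3/4}\le y\le n.
\]
On $\cG$, Lemmas~\ref{lem:pivot}(iii) and~\ref{lem:linear}(i) give $|\Delta|\le\mu_nW+C(W\wedge\theta)$. The display with $y=\theta$ shows that the second term contributes $o(q_n)$. Apply it with $y=n$ or $y=xn$ to the first term. Off $\cG$, use $|\Delta|\le n$.
\end{proof}

\section{Tail asymptotics: proof of Theorem~\ref{thm:tail}}\label{sec:tail}

\noindent\textbf{Proof roadmap.}
Lemma~\ref{lem:two} shows that all long loops form one cluster, apart from a negligible event. Lemma~\ref{lem:hit} computes the probability that the walk returns to the loop-erasure of a distant cell. Proposition~\ref{prop:tail} identifies this event with a deficit in $L_n$. Lemmas~\ref{lem:sep} and~\ref{lem:defect-law} transfer the result to the defect at the midpoint. Its mean determines the constant when $d=4$.

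Throughout the section, put
\[
 g:=\lceil m(\log n)^{-1/20}\rceil,\qquad v_n:=nh_ng^{1-d/2},\qquad \tilde\eps_n:=\bar p\,\kappa_m\,n^{2-d/2}.
\]
By (K2), $\tilde\eps_n=O(q_n)$. For $d=4$, $v_n\asymp(\log n)^{-11/20}$. For $d\ge5$, $v_n$ is of order $q_n$ times a power of $\log n$. In both cases $v_n^2=o(q_n)$.

\subsection{Two long loops}
Let $\cF^b$ be generated by the increments after time $b$. Let $E_b$ be the event that a long loop starts at or before $b-g$. Let $\cG'$ be the event that any two long loops start within $2g$ of each other and end within $2g$ of each other.

\begin{lem}\label{lem:two}
For $b\in[0,n]$, we have $\pr(E_b\mid\cF^b)\le Cv_n$ on $\{\cp(S[b,n])\le C_1nh_n\}$. Moreover, $\pr(\cG'^c)=o(q_n)$.
\end{lem}

\begin{proof}
On $E_b$, either $[0,b]$ contains a long loop or $S(-\infty,b-g]$ meets $S[b,n]$. The first event is independent of $\cF^b$ and has probability at most $Cv_n$ by Lemma~\ref{lem:loops}(i). For the second, apply~\eqref{eq:exit} to the walk run backwards from time $b$.

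Suppose that two long loops start more than $2g$ apart. Then for some multiple $b$ of $g$, the event $E_b$ holds and a long loop starts in $[b,b+g)$. The latter event is in $\cF^b$ and has probability at most $Cgh_nm^{1-d/2}$. Summing over $b$ and using~\eqref{eq:cap} gives the bound $Cv_n^2+Ce^{-c\log^2n}=o(q_n)$. Ending times are handled by time reversal.
\end{proof}

\subsection{Returns to the loop-erasure of a cell}
Let $A_i:=\LE[im,(i+1)m]$. For $x\in(0,1)$, define
\[
 F_i(x):=\{S_t\in A_i\text{ for some }t\text{ with }im+xn\le t\le n\},\qquad F(x):=\bigcup_{i<K}F_i(x).
\]

\begin{lem}\label{lem:hit}
For each $x\in(0,1)$, $\pr(F(x))=\tilde\eps_n\Psi(x)+o(q_n)$.
\end{lem}

\begin{proof}
\step{Step 1: last visits.} Let $T_i$ be the last time at which the infinite walk visits $A_i$. For $t\ge(i+1)m$,
\[
 \pr(T_i=t)=\E\sum_{y\in A_i}p_{t-(i+1)m}\big(y-S_{(i+1)m}\big)\,e_{A_i}(y).
\]
The trace of $I_i$ has diameter greater than $K^{1/4}\sqrt m$ with probability at most $Ce^{-c\sqrt K}=o(h_n)$. On that event, use $\cp(A_i)\le m+1$ and the uniform bound on $p_t$. Off it, the diameter is $o(\sqrt n)$ and the local limit theorem applies to consecutive pairs of times. Since $\E\cp(A_i)=m\kappa_m$, a Riemann sum gives, for fixed $\beta\in[0,1]$,
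\begin{equation}\label{eq:last}
 \sum_{i:\ im+xn\le n}\pr\big(im+xn\le T_i\le(1+\beta)n\big)
 =\tilde\eps_n\int_0^{1-x}\!\!\int_x^{1+\beta-s}u^{-d/2}\,du\,ds+o(q_n).
\end{equation}
For $\beta=0$, the double integral is $\Psi(x)$ and the $i$th event is contained in $F_i(x)$.

For $\beta>0$, condition at time $n$ and then at time $(i+1)m$. Two uses of~\eqref{eq:exit}, followed by~\eqref{eq:cap}, give
\[
 \pr\big(F_i(x),\ T_i>(1+\beta)n\big)\le Cn^{2-d}\,\E\big[\cp(A_i)^2\big]\le Cq_n^2/K^2.
\]
Letting $\beta\downarrow0$ in~\eqref{eq:last}, we obtain $\sum_i\pr(F_i(x))=\tilde\eps_n\Psi(x)+o(q_n)$.

\step{Step 2: overlaps.} Suppose that $F_{i'}(x)$ holds for some $i'<i$. Then either $E_{im}$ holds, or a loop of length at least $xn/2$ starts in $[im-g,im]$. The event $F_i(x)$ belongs to $\cF^{im}$. Lemmas~\ref{lem:two} and~\ref{lem:loops}(i) therefore give
\[
 0\le\sum_i\pr(F_i(x))-\pr(F(x))\le Cv_n\sum_i\pr(F_i(x))+CKgh_nn^{1-d/2}+CKe^{-c\log^2n}.
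\]
This is $o(q_n)$, because $v_n\to0$ and $Kg=o(n)$.
\end{proof}

\subsection{Tail equivalence for the length}
\begin{prop}\label{prop:tail}
For each $x\in(0,1)$ and any admissible choice of $m$,
\[
 \pr\big(L_n\le(1-x)\mu_nn\big)=\tilde\eps_n\Psi(x)+o(q_n).
\]
\end{prop}

\begin{proof}
\step{Step 1: the position of the loop.} Let $\cG''$ be the event that every loop in $[0,n]$ of length at least $xn/2$ starts in a cell $I_i$ with $\Gamma_i<g$, and more than $3g$ steps from both ends of that cell. By Lemma~\ref{lem:loops}(i), the second requirement fails with probability at most $CKgh_nn^{1-d/2}=o(q_n)$. For the first, condition at time $(i+2)m$ and use~\eqref{eq:exit}. The failure probability is at most
\[
 Cn^{1-d/2}\sum_{i<K}\E\big[\cp(S(I_i));\Gamma_i\ge g\big]\le Cq_n\,\pr(\Gamma_0\ge g)^{1/2}=o(q_n),
\]
by~\eqref{eq:cap} and Lemma~\ref{lem:gaps}. We work from now on in $\cG\cap\cG'\cap\cG''$.

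\step{Step 2: two alternatives.} Suppose that $(s_0,t_0)$ is a loop in $[0,n]$ of length at least $xn/2$, with $s_0\in I_i$. Let $c,c'$ be the first and last hubs of $J_i$ in $I_i$. They lie within $g$ of the ends of the cell. All long loops therefore start strictly between $c$ and $c'$, and they end within $2g$ of $t_0$. Consequently $c$ is a hub of $[0,n]$, and neither $[0,c]$ nor $[c',n]$ contains a long loop.

Put $\gamma:=\LE[c,c']$. By Lemma~\ref{lem:pivot}(ii), $A_i$ consists of $\LE[im,c]$, then $\gamma$, then $\LE[c',(i+1)m]$.

If $S[c'+1,n]$ avoids $\gamma$, Lemmas~\ref{lem:pivot} and~\ref{lem:linear}(ii) give
\begin{equation}\label{eq:alt1}
 L_n=L[0,c]+L[c,c']+L[c',n]\ge\mu_nn-C\theta.
\end{equation}
Otherwise, every visit to $\gamma$ during $[c'+1,n]$ closes a loop covering $c'$. That loop is long, so the visit takes place no earlier than $t_0-2g$. By Lemmas~\ref{lem:pivot}(i) and~\ref{lem:linear}(i), for some $u\ge t_0-2g$,
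\begin{equation}\label{eq:alt2}
 L_n\le L[0,c]+m+L[u,n]\le\mu_n\big(n-(t_0-s_0)\big)+C\theta.
\end{equation}

\step{Step 3: comparison with $F$.} Fix $0<\beta<\min\{x/4,1-x\}$ and let $n$ be large. Suppose that $L_n\le(1-x)\mu_nn$. By Lemma~\ref{lem:linear}(ii) and the definition of $\cG'$, there is a long loop with $t_0-s_0\ge(x-\beta/2)n$. Since~\eqref{eq:alt1} fails, $\gamma\subset A_i$ is visited at a time in $[t_0-2g,n]$. Thus $F_i(x-\beta)$ holds.

Conversely, suppose that $F_i(x+\beta)$ holds, through a visit at time $t_0$. Choose $s_0\in I_i$ with $S_{s_0}=S_{t_0}$. Step~2 applies to this loop. No long loop starts in $[im,c]$ or in $[c',(i+1)m]$, so $S_{t_0}\in\gamma$. Hence~\eqref{eq:alt2} holds, and $L_n\le(1-x)\mu_nn$.

Up to an event of probability $o(q_n)$, we have shown that
\[
 F(x+\beta)\subset\{L_n\le(1-x)\mu_nn\}\subset F(x-\beta).
\]
Apply Lemma~\ref{lem:hit} and let $\beta\downarrow0$.
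\end{proof}

Put $\bar D_n:=1-L_n/(\mu_nn)$. Then $\bar D_n\le1$, and $\bar D_n\ge-o(1)$ on $\cG$. So for every bounded continuous $f$ that vanishes near $0$,
\begin{equation}\label{eq:test}
 \E f(\bar D_n)=\tilde\eps_n\int_0^1f(u)(1-u)u^{-d/2}\,du+o(q_n).
\end{equation}

\subsection{The defect at the midpoint}
In this subsection $d\in\{4,6\}$ and $z=\lfloor n/2\rfloor$. Let $\Delta$ be the defect of $[0,n]$ at $z$, and put
\[
 D':=\mu_nz-L[0,z],\qquad D'':=\mu_n(n-z)-L[z,n],\qquad \omega:=(\theta/n)^{1/3}.
\]
Then $\mu_nn-L_n=D'+D''+\Delta$. A bar denotes division by $\mu_nn$.

\begin{lem}\label{lem:sep}
Outside an event of probability $o(q_n)$,
\[
 \min\{|\Delta|,\,|D'|+|D''|\}\le C(\theta+\omega\mu_nn).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:loops}(i), a loop of length at least $\omega n$ has an endpoint within $4\theta$ of $z$ with probability at most $Cq_n\omega^{4-d/2}=o(q_n)$. Exclude this event, and work on $\cG\cap\cG'$.

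Suppose that neither half of $[0,n]$ contains a loop of length at least $\omega n$. Then the long loops within each half lie in an interval of length $\omega n+4g$. Lemma~\ref{lem:linear} bounds $|D'|+|D''|$ as claimed.

Suppose instead that $[0,z]$ contains such a loop. Then all long loops end before $z-3\theta$. By Lemma~\ref{lem:linear}(iii), $[0,n]$ has a hub $c\in[z-3\theta,z]$. Hence $\Delta=L[c,z]+L[z,n]-L[c,n]$. There is no long loop in $[c,n]$, so $|\Delta|\le C\theta$ by Lemma~\ref{lem:linear}. If the loop lies in $[z,n]$, argue in the same way with a hub in $[z,z+3\theta]$.
\end{proof}

\begin{lem}\label{lem:defect-law}
Take $m$ to be the power of two in $(n/(2K_n),n/K_n]$. Then
\[
 \E\bar\Delta=\tilde\eps_n\log2+o(q_n)\quad(d=4),\qquad
 \E\bar\Delta^2=\tilde\eps_n\log2+o(q_n)\quad(d=6).
\]
\end{lem}

\begin{proof}
This $m$ is also admissible for the lengths $z$ and $n-z$, and $\mu_z/\mu_n\to1$. Let $f$ be bounded and Lipschitz, and let it vanish on $[-x,x]$ for some $x>0$. Applying~\eqref{eq:test} to each half gives
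\[
 \E f(\bar D')+\E f(\bar D'')=\tilde\eps_n\int_0^{1/2}f(u)(1-2u)u^{-d/2}\,du+o(q_n).
\]
Fix $\beta<x/4$. The variables $D'$ and $D''$ are independent. Together with Lemma~\ref{lem:sep}, this shows that, outside an event of probability $o(q_n)$, at most one of $|\bar D'|,|\bar D''|,|\bar\Delta|$ exceeds $\beta$. In that case
\[
 |f(\bar D_n)-f(\bar D')-f(\bar D'')-f(\bar\Delta)|\le C\beta.
\]
The left side vanishes unless one of the three variables exceeds $x/2$ in absolute value. This has probability $O(q_n)$, by~\eqref{eq:test} and Lemma~\ref{lem:defect}. Letting $\beta\downarrow0$, we get
\[
 \E f(\bar\Delta)=\tilde\eps_n\int_0^1f(u)\min\{u,1-u\}\,u^{-d/2}\,du+o(q_n).
\]
The variable $\bar\Delta$ is bounded by a constant on $\cG$, and by $1/\mu_n$ everywhere. Lemma~\ref{lem:defect} controls its small values. So the formula extends to $f(u)=u$ for $d=4$ and to $f(u)=u^2$ for $d=6$. In both cases the integral is $\int_0^1\min\{u,1-u\}\,du/u=\log2$.
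\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
The upper tail follows from Lemma~\ref{lem:linear}(i). For $d\ge5$, we have $\tilde\eps_n\sim\eps_n$ by Lemma~\ref{lem:const}, and Proposition~\ref{prop:tail} finishes the proof.

Let $d=4$. For even $n$, $\E\Delta=n(\mu_{n/2}-\mu_n)$. Lemma~\ref{lem:defect-law} therefore gives
\begin{equation}\label{eq:flow}
 \mu_{n/2}/\mu_n=1+\tilde\eps_n\log2+o(1/\log n).
\end{equation}
Put $\lambda_j:=\tilde\eps_{2^j}\log2$, with $m$ as in that lemma. Take logarithms in~\eqref{eq:flow} and use Lemma~\ref{lem:const}(iii). For each $t>1$,
\[
 \sum_{J<j\le tJ}\lambda_j\to\tfrac13\log t,\qquad \sum_{J/t<j\le J}\lambda_j\to\tfrac13\log t.
\]
By Lemma~\ref{lem:const}(i), $\lambda_{j'}\le\lambda_j+o(1/j)$ uniformly in $j'\ge j$. Hence
\[
 \frac{\log t}{3(t-1)}\le\liminf_{J\to\infty}J\lambda_J\le\limsup_{J\to\infty}J\lambda_J\le\frac{\log t}{3(1-1/t)}.
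\]
Letting $t\downarrow1$ gives $\tilde\eps_{2^j}\sim1/(3\log 2^j)$.

The value of $m$ used for $2^j$ is admissible for all $n\in[2^j,2^{j+1})$. Proposition~\ref{prop:tail} now gives the lower tail for all $n$. The probability in that proposition does not depend on $m$, so $\tilde\eps_n\sim1/(3\log n)$ for every admissible choice. Since $\bar p=4/\pi^2$, this says that $\kappa_m\sim\pi^2/(12\log m)$.
\end{proof}

\section{Gaussian fluctuations: proof of Theorem~\ref{thm:gauss}}\label{sec:gauss}

By Lemma~\ref{lem:const}(ii), we may center at $\E L_n$.

\subsection{Dimensions seven and higher}
Use~\eqref{eq:merge} with a fixed $b$. By~\eqref{eq:W},
\[
 \sd\Big(\sum_j\Sigma_j\Big)\le C\sum_{j\ge1}\Big(\frac n{2^jb}\Big)^{1/2}(2^jb)^{1/4}\le C\sqrt n\,b^{-1/4}.
\]
It follows that every limit point of $\sd(L_n)/\sqrt n$ lies within $Cb^{-1/4}$ of $\sd(L_b)/\sqrt b$. So $\sd(L_n)/\sqrt n$ converges to some $\sigma<\infty$. Apply the classical central limit theorem to the bounded independent variables $X_i$, and then let $b\to\infty$. This proves convergence to $\mathrm N(0,\sigma^2)$.

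To show $\sigma>0$, group the steps after the first into consecutive pairs. Call a pair \emph{idle} if it equals $(-e,e)$, where $e$ is the preceding step. An idle pair changes neither the position nor the last step. It also leaves the loop-erasure unchanged, because the site to which it steps back is either the penultimate vertex of the current loop-erasure or is not on it.

Each pair is idle with probability $(2d)^{-2}$, independently of the past. The law of a non-idle pair depends only on the last step. Hence $L_{2k+1}=\tilde L_{N_k}$, where $\tilde L$ is a process that does not depend on $k$, and $N_k$ is an independent binomial variable with parameters $k$ and $1-(2d)^{-2}$.

For $k'=k+\lfloor\sqrt k\rfloor$, the total variation distance between the laws of $N_k$ and $N_{k'}$ stays bounded away from $1$. The same is then true for $L_{2k+1}$ and $L_{2k'+1}$. If $\sigma=0$, these two variables concentrate within $o(\sqrt k)$ of points that are about $2\mu\sqrt k$ apart. This is a contradiction.

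\subsection{Dimension six}
Let $\Delta$ be the midpoint defect and put $U:=D'+D''$. By~\eqref{eq:sd} and Lemma~\ref{lem:const}(ii), $\|U\|_2\le C\sqrt n\log n$. By~\eqref{eq:W}, $\E|\Delta|\le C\log n$. Lemma~\ref{lem:sep} gives $\min\{|\Delta|,|U|\}\le y:=Cn(\log n)^{-3}$ outside an event of probability $o(1/n)$. Since $\E(W\wedge y)^2\le Cy$,
\[
 \E|\Delta U|\le\|W\wedge y\|_2\|U\|_2+y\,\E|\Delta|+n^2\cdot o(1/n)=o(n).
\]
Thus the covariance of $\Delta$ and $U$ is $o(n)$. Lemma~\ref{lem:defect-law} now gives
\[
 \var L_n=\var L_{\lfloor n/2\rfloor}+\var L_{\lceil n/2\rceil}+\mu^2\lambda n\log2+o(n).
\]
Iterating this relation proves $\var L_n\sim\mu^2\lambda n\log n$.

For the limit law, take $b=\lceil\sqrt n\rceil$ in~\eqref{eq:merge}. The $X_i$ are independent and bounded by $b=o(\sqrt{n\log n})$. Their total variance is asymptotic to $\mu^2\lambda n\log b\sim\frac12\mu^2\lambda n\log n$. Lindeberg's theorem gives the stated limit for their centered sum.

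Each $\Sigma_j$ has standard deviation at most $C\sqrt n$. So the centered terms with $2^j\le\log n$ contribute $O(\sqrt n\log\log n)$ in $L^2$. The other terms satisfy $\E|\Sigma_j|\le C2^{-j}\sqrt n\log n$, and together they contribute $O(\sqrt n)$ in $L^1$. Both errors are $o(\sqrt{n\log n})$. \qed

\section{Stable fluctuations: proof of Theorem~\ref{thm:stable}}\label{sec:stable}

In this section $d\in\{4,5\}$, except in the proof of Corollary~\ref{cor:rho}. Recall that $\eps_n\asymp q_n$.

\subsection{Small deviations of a block}
\begin{lem}\label{lem:ui}
If $f$ is continuous and $|f(u)|\le Cu^2$, then
\[
 \eps_n^{-1}\E f(\bar D_n)\to\int_0^1f(u)(1-u)u^{-d/2}\,du.
\]
\end{lem}

\begin{proof}
The variable $\bar D_n$ is bounded by a constant on $\cG$, and by $1/\mu_n$ everywhere. In view of~\eqref{eq:test}, it is enough to prove
\begin{equation}\label{eq:ui}
 \lim_{x\downarrow0}\limsup_{n\to\infty}q_n^{-1}\E(|\bar D_n|\wedge x)^2=0.
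\end{equation}
Use~\eqref{eq:merge} with $b=1$, and bound the defects by Lemma~\ref{lem:defect}. The largest scale dominates the resulting sum, so $\var L_n\le C(\mu_nn)^2q_n$.

Next fix $k$ and use~\eqref{eq:merge} with $b=\lceil n/k\rceil$. This writes $\bar D_n=A+A'$, where $A$ comes from the centered blocks and $A'$ from the centered defects. The variance bound gives $\E A^2\le Ck^{-1/2}q_n$ for large $n$, with $C$ independent of $k$.

There are fewer than $k$ defects, each belonging to an interval of length between $n/k$ and $n$. By Lemma~\ref{lem:defect}, their normalized means are $O(q_n)$, and
\[
 \E(|A'|\wedge x)^2\le C_k\sqrt x\,q_n+o(q_n).
\]
Let $n\to\infty$, then $x\downarrow0$, and then $k\to\infty$ to obtain~\eqref{eq:ui}.
\end{proof}

With $f(u)=u^2$, the integral is $1/2$ for $d=4$ and $4/3$ for $d=5$. This proves the variance asymptotics in Theorem~\ref{thm:stable}.

\subsection{The functional limit}
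We use the following statement from~\cite[Lemma~6.2(ii)]{CD26}. Let $w$ be a right-continuous step function for a partition $0=s_0<\dots<s_{k+1}=1$, and let $y\in D[0,1]$ satisfy $|y(1)-w(1)|\le\delta$. Suppose that on each $[s_j,s_{j+1})$ there is a monotone c\`adl\`ag function $g_j$ with $g_j(s_j)=w(s_j)$, $|g_j(s_{j+1}-)-w(s_{j+1})|\le\delta$ and $|y-g_j|\le\delta$. Then
\begin{equation}\label{eq:M1}
 d_{M_1}(y,w)\le2\delta+\max_j(s_{j+1}-s_j).
\end{equation}

Fix a power of two $R$, and put $B:=Rb_n$ and $k:=\lfloor n/B\rfloor$. The choice of $b_n$ gives $k\eps_B\to R^{1-d/2}$, and $\mu_B/c_n\to1$. Below, the constants $C$ do not depend on $R$.

\step{Step 1: independent blocks.} Let $r_R:=\log R$ for $d=4$ and $r_R:=0$ for $d=5$. Define
\[
 V_n(t):=\sum_{0\le i<\lfloor nt/B\rfloor}\Big(\frac{L[iB,(i+1)B]-\mu_BB}{c_nb_n}-\frac Bn\,r_R\Big).
\]
The summands are i.i.d. Apply Lemma~\ref{lem:ui} at length $B$ with $f(u)=e^{-i\xi Ru}-1+i\xi Ru$. It shows that $V_n(1)$ converges to the law with characteristic exponent
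\[
 \psi_R(\xi)=\int_0^R(e^{-i\xi u}-1+i\xi u)\Big(1-\frac uR\Big)u^{-d/2}\,du-i\xi r_R.
\]
By Skorokhod's theorem for random walks, $V_n$ converges in the $J_1$ topology to the L\'evy process $\cX^R$ with exponent $\psi_R$; see~\cite[Chapters~15 and~16]{Kal02}.

As $R\to\infty$, we have $\psi_R\to\psi$. For $d=4$ this uses $\int_1^R(1-u/R)\,du/u=\log R-1+1/R$. Hence $\cX^R\tod\cX$ in $J_1$, and therefore in $M_1$.

\step{Step 2: junctions and centering.} Let $w_n(t):=\cX_n(\lfloor nt/B\rfloor B/n)$. Let $\Delta_i$ be the defect of $[(i-1)B,(i+1)B]$ at $iB$. If all gaps of $[0,n]$ are shorter than $B/2$, Lemma~\ref{lem:pivot} gives
\[
 L_{jB}=\sum_{0\le i<j}L[iB,(i+1)B]-\sum_{0<i<j}\Delta_i\qquad\text{for all }j\le k.
\]
By Lemma~\ref{lem:gaps}, this condition fails with probability at most $CR^{1-d/2}$ for large $n$. Lemma~\ref{lem:defect}, with $\nu=1$ and $x$ of order $1/R$, gives
\[
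 \limsup_{n\to\infty}\E\Big[1\wedge\sum_{0<i<k}\frac{|\Delta_i|}{c_nb_n}\Big]\le CR^{1-d/2}\cdot R\cdot R^{-1/2}\le CR^{-1/2}.
\]

It remains to compare the centerings. For $d=5$, Lemma~\ref{lem:const}(ii) gives $n|\mu_B-\mu|/b_n\le CR^{-1/2}$. For $d=4$, applying~\eqref{eq:flow} a total of $\log_2R$ times gives
\[
 \frac{n(\mu_B-c_n)}{c_nb_n}\to-\log R.
\]
In both cases, for every $\delta>0$,
\begin{equation}\label{eq:close}
 \lim_{R\to\infty}\limsup_{n\to\infty}\pr\big(\|w_n-V_n\|_\infty>\delta\big)=0.
\end{equation}

\step{Step 3: inside the blocks.} Keep $R$ fixed. Apply Lemma~\ref{lem:linear} at length $B$ to each block $[iB,(i+1)B]$, $0\le i\le k$. Since $k\asymp1/q_B$, all the corresponding events $\cG$ hold with probability tending to $1$. For integers $s\le t$ in one block, Lemma~\ref{lem:pivot}(i) then gives
\[
 L_t-L_s\le\max_{s\le u\le t}L[u,t]\le\mu_B(t-s)+C\theta_B.
\]
As $\theta_B=o(c_nb_n)$, the increases of $\cX_n$ within blocks are uniformly $o(1)$. So on each block, $\cX_n$ is uniformly within $o(1)$ of its running minimum, which is continuous and monotone.

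Now consider the final, incomplete block. With probability tending to $1$, $[kB,(k+1)B]$ contains no loop that is long at scale $B$, by Lemma~\ref{lem:loops}(i). Also, by Lemma~\ref{lem:gaps}, the defect of $[0,n]$ at $kB$ is at most $\theta_B$ in absolute value with probability tending to $1$. Lemma~\ref{lem:linear} then shows that $\cX_n(1)-w_n(1)\to0$ in probability.

Take the running minima as the functions $g_j$ in~\eqref{eq:M1}. Since $B/n\to0$, we obtain $d_{M_1}(\cX_n,w_n)\to0$ in probability. The uniform distance dominates $d_{M_1}$. Combining this with~\eqref{eq:close} and Step~1, the approximation theorem~\cite[Theorem~3.2]{Bil99} gives $\cX_n\tod\cX$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:rho}]
Take $g=\lceil n/\log^2n\rceil$ for $d=4$ and $g=\lceil\log n\rceil$ for $d\ge5$. By Lemma~\ref{lem:gaps}, $[n-g,n]$ contains a hub $c$ of $[0,\infty)$ with probability tending to $1$. By~\eqref{eq:survive}, both $\rho_n$ and $L_n$ then lie in $[L_c,L_c+g]$. In every dimension, $g$ is negligible compared with the scale of the fluctuations.
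\end{proof}

\end{document}
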